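\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{nthm}{Theorem}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Ga{\Gamma}
\def\eps{\varepsilon}
\def\B{\mathbf{B}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\H{\mathbf{H}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cK{\mathcal{K}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Convex cocompact subgroups of $\PU(2,1)$ with prescribed critical exponents}
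\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every number in $[0,4]$ is the critical exponent of a convex cocompact isometry group of the complex hyperbolic plane. We also exhibit a cocompact lattice in $\PU(2,1)$ whose convex cocompact subgroups have critical exponents dense in $[0,4]$. Thus, in dimension two, Yue's gap conjecture fails, and there is no gap anywhere else in the interval either.
\end{abstract}

\section{Introduction}

Which numbers occur as critical exponents of discrete isometry groups of a rank one symmetric space? The answer depends on the space. Corlette \cite{Corlette} used Property (T) to show that a discrete isometry group $\Ga$ of the quaternionic hyperbolic $m$-space, $m\ge2$, has either $\delta_\Ga=4m+2$ or $\delta_\Ga\le 4m$, and he found a similar gap for the Cayley plane. In real hyperbolic $3$-space, on the other hand, the exponents of convex cocompact groups accumulate at the maximum \cite{Sullivan}. Li and Wise \cite{LW} ruled out such a gap for subgroups of compact special groups. Coulon, Louvaris, Wise, and Yehuda \cite{CLWY} showed that the growth rates of the quasiconvex subgroups of any hyperbolic group are dense in the lower half of the possible range.

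The complex hyperbolic space $\H^m_\C$, where the maximum is $2m$, falls between these cases. Its isometry group does not have Property (T), but for $m\ge2$ its cocompact lattices cannot be cut along quasiconvex walls \cite{DG}. Dey and Liu \cite{DL} used holomorphic maps to Riemann surfaces instead.

\begin{nthm}[Dey--Liu]
For $m=2,3$, there are finitely generated discrete subgroups $\Ga_n<\PU(m,1)$ with $\delta_{\Ga_n}<2m$ and $\delta_{\Ga_n}\to 2m$.
\end{nthm}

Their groups contain an infinite normal subgroup of a lattice, so they have full limit set and are geometrically infinite. As they note, this leaves the following conjecture untouched; see \cite[Conjecture 10.4]{Kapovich}.

\begin{conjecture}[Yue]
A convex cocompact subgroup of $\PU(m,1)$ which is not a lattice has critical exponent at most $2m-1$.
\end{conjecture}

We determine the set of critical exponents of convex cocompact groups for $m=2$.

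\begin{maintheorem}\label{mainthm}
For every $t\in[0,4]$, there exists a torsion-free convex cocompact subgroup of $\PU(2,1)$ with critical exponent $t$.
\end{maintheorem}

By \cite{Corlette}, the limit set of this group has Hausdorff dimension $t$ in the Carnot metric. The groups for $2<t<4$ are built by combination and deformation from subgroups of one lattice.

\begin{maintheorem}\label{thm:lattice}
Let $\Ga<\PU(2,1)$ be the cocompact Deligne--Mostow lattice with weights $(3,3,3,1,6)/8$. The critical exponents of the convex cocompact subgroups of infinite index in $\Ga$ form a dense subset of $[0,4)$.
\end{maintheorem}

The construction starts from a surjection $\varphi$ onto $\Ga$ from a subgroup of index four in $\Ga$. Non-injective surjections between Deligne--Mostow lattices go back to Mostow \cite{Mostow80}, and were studied systematically by Toledo \cite{Toledo} and Deraux \cite{Deraux}. This one can be iterated, and the kernels of its iterates have critical exponents tending to $4$. The main work, done in \S\ref{sec:construction}, is to show that the preimage under $\varphi$ of a convex cocompact group is a directed union of convex cocompact groups. We use Morse theory for hyperplane arrangements, in the spirit of \cite{GM,AB}, to present this preimage as a tower similar to those of Sela \cite{Sela}. The intermediate exponents are obtained in \S\ref{sec:proof}. There we borrow from \cite{CLWY} the idea of modifying a graph of large girth one edge at a time.

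\section{Preliminaries}

Let $\B=\H^2_\C$ be the unit ball, with sectional curvature in $[-4,-1]$. We represent points by vectors of norm $-1$ for the form $\ip{x,x}=-|x_0|^2+|x_1|^2+|x_2|^2$, so that $\cosh d(x,y)=|\ip{x,y}|$. For a null vector $\xi$, the function $\log|\ip{\cdot,\xi}|$ is a Busemann function, and hence is convex. We write $N_r(C)$ for the $r$-neighborhood of $C$. The convex hull of a quasiconvex set lies in a neighborhood of it whose size depends only on the quasiconvexity constant \cite{Bowditch}.

A subgroup of a cocompact lattice is convex cocompact if and only if it is finitely generated and undistorted. The intersection of two such subgroups is again convex cocompact. A convex cocompact subgroup of infinite index has nonempty domain of discontinuity and critical exponent less than $4$ \cite{Corlette}. We call a group \emph{exhaustible} if it is a directed union of convex cocompact subgroups.

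For a discrete group $H<\PU(2,1)$, let $\lambda_0(H)$ be the bottom of the $L^2$-spectrum of $\B/H$.

\begin{theorem}[Elstrodt--Patterson--Sullivan--Corlette; see {\cite[Theorem 4.2]{Corlette}}]\label{thm:EPSC}
If $\delta_H\le2$, then $\lambda_0(H)=4$. If $\delta_H\ge 2$, then $\lambda_0(H)=\delta_H(4-\delta_H)$.
\end{theorem}

\begin{lemma}\label{lem:spec}
Let $H<\PU(2,1)$ be discrete and torsion-free.
\begin{enumerate}[label=(\roman*)]\itemsep0em
\item If $H$ is the directed union of subgroups $H_i$, then $\lambda_0(H)=\inf_i\lambda_0(H_i)$.
\item If $N$ is normal in $H$ and $H/N$ is amenable, then $\lambda_0(N)=\lambda_0(H)$.
\end{enumerate}
\end{lemma}

Part (i) holds because every compact subset of $\B/H$ lifts to some $\B/H_i$. Part (ii) is proved in \cite{BMP}. We also use two results on convex cocompactness.

\begin{theorem}[\cite{BCLS}]\label{thm:cont}
The critical exponent is continuous on the space of convex cocompact representations of a nonelementary hyperbolic group in $\PU(2,1)$.
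\end{theorem}

\begin{theorem}[\cite{BF,BW}]\label{thm:lqc}
An amalgam of two hyperbolic groups over a cyclic subgroup which is malnormal in one factor is hyperbolic. If a hyperbolic group is obtained from finite groups by finitely many amalgamations over cyclic subgroups, then all its finitely generated subgroups are undistorted.
\end{theorem}

Throughout,
\[
\zeta=e^{\pi i/4},\qquad \eps=1+\sqrt2,\qquad k=\sqrt{\eps},\qquad \sigma=\sqrt{2\eps}=\sqrt{\eps^2-1}.
\]

\section{Main construction}\label{sec:construction}

\subsection{A virtual endomorphism}

Let $X$ be the blow-up of $\P^2$ at $(1:1:1)$. Make it an orbifold by putting weight $2$ on the coordinate lines, weight $4$ on the lines $x=y$, $y=z$, $z=x$, and weight $8$ on the exceptional curve. Let $X_1$ be the blow-up of $X$ at the three coordinate points, with weight $4$ on all six lines and weight $8$ on all four exceptional curves. These are the Deligne--Mostow orbifolds of configurations $(x,y,z,0,\infty)$ with weights $(3,3,3,1,6)/8$ and $(3,3,3,3,4)/8$. By \cite{DM}, $X=\B/\Ga$ and $X_1=\B/\Ga_1$ for cocompact lattices $\Ga$ and $\Ga_1$.

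There are two natural maps $X_1\to X$. First, pull $X$ back under $(x:y:z)\mapsto(x^2:y^2:z^2)$. The result is $\P^2$ blown up at the four points $(\pm1:\pm1:1)$, with weight $8$ on the exceptional curves and weight $4$ on the six lines joining these points. It is isomorphic to $X_1$. We thus get an orbifold covering $\pi:X_1\to X$, and we regard $\Ga_1$ as a subgroup of index $4$ in $\Ga$.

Second, there is the blow-down $\psi:X_1\to X$. The local group of $X$ at a coordinate point is the reflection group $G(8,2,2)$, whose center has order $8$. Hence $\psi$ is a map of orbifolds. It induces a surjection and an equivariant holomorphic map
\[
\varphi:\Ga_1\to\Ga,\qquad \Psi:\B\to\B .
\]
The map $\Psi$ is Lipschitz by cocompactness. Let $R=\ker\varphi$.

From now on, a \emph{line} is a complex geodesic in $\B$ lying over a coordinate line of $X$, and a \emph{node} is a point of $\B$ lying over a coordinate point. Lines meet only at nodes, and eight lines pass through each node. Comparing the weights of $X_1$ and $X$ gives the following description.
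\begin{equation}\label{eqn:blowup}
\text{$\B/R$ is the blow-up of $\B$ at the nodes, with weight $2$ along the lines.}
\end{equation}
In particular, each line determines a conjugacy class of involutions in $R$, its \emph{meridians}. Each node contributes the group $\ip{t_1,\dots,t_8\mid t_i^2,\ t_1\cdots t_8}$ of its exceptional curve. This group embeds in $R$, since the curve is covered by a mirror of $\Ga_1$.

Let $\Ga_n$ be the domain of $\varphi^n$, which has index $4^n$ in $\Ga$, and let $R_n=\ker\varphi^n$.

\begin{lemma}\label{lem:kernel}
$\lambda_0(R_n)=O(2^{-n})$. Consequently, $\delta_{R_n}\to4$.
\end{lemma}

\begin{proof}
Let $\pi_n,\psi_n:\B/\Ga_n\to X$ be the covering map and the map induced by $\Psi^n$. Then $\psi_n$ is birational and $\pi_n\psi_n^{-1}=(\pi\psi^{-1})^n$, where $\pi\psi^{-1}$ comes from a morphism $\P^2\to\P^2$ given by quadrics. Let $h$ be the hyperplane class and $E$ the exceptional curve of $X$. The orbifold canonical class $K_X=\frac34h-\frac38E$ is represented by a positive multiple of the K\"ahler form. Since $K_X$ and $h$ are nef,
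\[
\int_{\B/\Ga_n}|d\Psi^n|^2={\rm const}\cdot(\psi_n^*K_X\cdot\pi_n^*K_X)\le{\rm const}\cdot(\psi_n^*h\cdot\pi_n^*h)={\rm const}\cdot 2^n .
\]
Fix $f\in C_c^\infty(\B)$ with $\sum_{\gamma\in\Ga}f^2\circ\gamma\ge1$. The function $f\circ\Psi^n$ on $\B/R_n$ has compact support. Its energy is $O(2^n)$, and its squared $L^2$-norm is at least ${\rm vol}(\B/\Ga_n)=4^n\,{\rm vol}(X)$.
\end{proof}

The rest of this section proves the following statement.

\begin{proposition}\label{prop:key}
If $H<\Ga$ is a torsion-free convex cocompact subgroup of infinite index, then $H^+=\varphi^{-1}(H)$ is exhaustible.
\end{proposition}

\subsection{Lines and nodes}

\begin{lemma}\label{lem:arr}
The group $\Ga$ is residually a finite $2$-group. For each node $p$, there are orthonormal coordinates in which $p=(1,0,0)$ and the following hold.
\begin{enumerate}[label=(\roman*)]\itemsep0em
\item The lines through $p$ are $L_j=\{x_2=\zeta^jx_1\}$. The set of all lines is preserved by exchanging $x_1$ and $x_2$, and by multiplying either of them by $\zeta$.
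\item A node $q\ne p$ on $L_j$ either satisfies $\cosh^2d(p,q)\ge9+6\sqrt2$, or equals $(\eps,k\omega,k\omega')$ with $\omega,\omega'\in\ip{\zeta}$. In the second case we call $q$ \emph{adjacent} to $p$, and $(1,0,k\omega')^\perp$ is a line through $q$.
\item The bidisc $\Omega_p=\{|x_1/x_0|<0.52,\ |x_2/x_0|<0.52\}$ meets no line other than the $L_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Allowing permutations of the three equal weights gives a group $\widetilde\Ga\supset\Ga$, which acts transitively on lines and on nodes \cite{Mostow86}. It is an irreducible group generated by complex reflections $T,S_1,S_2$ with multipliers $-1,\zeta,\zeta$, subject to the braid relations of type $B_3$. The subgroup $\Ga$ is normally generated by $T$ and $S_1^2$. The braid relations force the inner products of the unit polar vectors, for the pairs $(T,S_1)$, $(S_1,S_2)$, $(T,S_2)$, to have squared moduli $1/2$, $|1-\zeta|^{-2}$, $0$. This determines the group. In coordinates $y$ with $x=(y_0,ky_1,ky_2)$, we may therefore take the polar vectors to be
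\[
(0,1,-1),\qquad(0,1,0),\qquad(1+\zeta,1,1).
\]
The point $p=(1,0,0)$ fixed by $T$ and $S_1$ is a node, and (i) follows. All three reflections preserve
\[
\Lambda=\{y\in\Z[\zeta]^3: y_1\equiv y_2 \bmod (1-\zeta)\},
\]
and $T,S_1^2$ act trivially on $\Lambda/(1-\zeta)\Lambda$. The adjoint action thus embeds $\Ga$ in a principal congruence subgroup at the prime above $2$, which is residually a finite $2$-group.

Nodes are represented by vectors of $\Lambda$ of norm $-1$, and lines have polar vectors in $\Lambda$ of norm $2\eps$. Note that Galois conjugation on $\Z[\sqrt2]$ sends $\eps$ to $-1/\eps$, and that $|y|^2$ has nonnegative conjugate for $y\in\Z[\zeta]$.

(ii) By (i), we may take $j=0$. A node $(y_0,y,y)\ne p$ satisfies $|y_0|^2=1+2\eps|y|^2$, so the conjugate of $|y|^2$ lies in $(0,\eps/2]$. Hence $|y|^2\ge2+\sqrt2$ or $|y|^2=1$. The first case gives $|y_0|^2\ge9+6\sqrt2$. In the second, $y$ and $y_0/\eps$ are roots of unity. One such node is $S_2p=(\eps\zeta^{-1},-i,-i)$. It lies on the line with polar vector $S_2(0,1,-\zeta^{-1})=-(1+\zeta)(1,0,\zeta^{-1})$. The symmetries in (i) give the general case.

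(iii) A line missing $p$ has a polar vector with $0<|y_0|^2=\eps(|y_1|^2+|y_2|^2-2)$. The conjugate of $|y_0|^2$ lies in $(0,2/\eps]$, so $|y_0|^2\ge\eps^2$ or $|y_0|^2=2+\sqrt2$. In the first case the distance $d$ from $p$ to the line satisfies $\sinh^2d\ge\eps/2$, so $\tanh d>0.739>0.52\sqrt2$. In the second case $|y_1|^2+|y_2|^2=2+\sqrt2$, which forces $y_1y_2=0$. Then $|x_1/x_0|$ or $|x_2/x_0|$ equals $1/k>0.64$ along the line.
\end{proof}

The next two lemmas contain all the special geometry that we need. For a function $\rho$ on $\B$ and a line $L$, we call $\rho(L)=\inf_L\rho$ the \emph{height} of $L$.

\begin{lemma}\label{lem:three}
Let $\rho=\log|\ip{\cdot,\xi}|$, where $\xi$ is a boundary point, or a point of $\B$ lying on no line. Then no line is among the three highest lines at two different nodes, even if ties are allowed.
\end{lemma}

\begin{proof}
The height of a line is an increasing function of $|\ip{r,\xi}|$, where $r$ is its unit polar vector. Suppose $L=r^\perp$ is among the three highest at $p$ and at $q$. Scale $\xi$ so that $\ip{r,\xi}=1$. The lines through $p$ have polar vectors $r\cos\theta+e\sin\theta$, $\theta\in\frac\pi8\Z$, for a unit vector $e$ orthogonal to $p$ and $r$. Define $e'$ likewise at $q$, and put $P=\ip{e,\xi}$, $P'=\ip{e',\xi}$. Up to an additive constant,
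\[
|\cos\theta+P\sin\theta|^2=\tfrac12(1-|P|^2)\cos2\theta+\re P\,\sin2\theta .
\]
Since $\tan(3\pi/8)=\eps$, the hypothesis says that
\begin{equation}\label{eqn:top}
|P|^2\le1-2|\re P|/\eps,\qquad |P'|^2\le1-2|\re P'|/\eps .
\end{equation}
In particular, $p$ and $q$ are within distance $\sinh^{-1}(1)$ of the minimum point of $\rho|_L$. So $\cosh d(p,q)\le3$, and they are adjacent.

We may now take $q=(\eps,k,k)$, $r=(0,1,-1)/\sqrt2$, and $e=i(0,1,1)/\sqrt2$. Because $(1,0,k)^\perp$ is a line through $q$, we may take $e'=\sigma p-i\eps e$. The inequality $\ip{\xi,\xi}\le0$ reads $|\ip{p,\xi}|^2\ge1+|P|^2$, and it implies
\[
2\eps\le|P|^2+|P'|^2+2\eps\,|\im(P\overline{P'})| .
\]
Put $z=|\re P|+|\re P'|$. By \eqref{eqn:top}, $|P|^2+|P'|^2\le2-2z/\eps$ and $|\im(P\overline{P'})|\le\min(z,1-z/\eps)$. The resulting upper bound is less than $2\eps$ unless $z=1/\sqrt2$, where it equals $2\eps$. Equality would force $|P|=|P'|<1$. But then $|\im(P\overline{P'})|<z$, a contradiction.
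\end{proof}

\begin{lemma}\label{lem:tube}
Let $S$ be a set of nodes within bounded distance of a geodesic with endpoints $\xi,\xi'\in\partial\B$. Suppose that every line through a node of $S$ contains a second node of $S$, unless its boundary contains $\xi$ or $\xi'$. Then $S$ is empty.
\end{lemma}

\begin{proof}
Suppose not. The function $g(x)=|\ip{x,\xi}\ip{x,\xi'}/\ip{\xi,\xi'}|$ is bounded on $S$. Translating by elements of $\Ga$ and passing to a limit, which preserves the hypothesis, we may assume that $g|_S$ attains its maximum at a node $p$. Rescale so that $g(p)=1$. In the coordinates of Lemma \ref{lem:arr},
\[
g(x)=|x_0-ux_1-vx_2|\,|x_0-u'x_1-v'x_2|
\]
for unit vectors $(u,v),(u',v')\in\C^2$. The proof has four steps.

\smallskip
\emph{Step 1: a single line through $p$.}
Put
\[
\alpha=(u+\zeta^jv)/\sqrt2,\qquad a=|\alpha|,\qquad \Sigma=a^2+a'^2,\qquad D=|a^2-a'^2|,
\]
where primes refer to $(u',v')$. Suppose $L_j$ contains another node of $S$. As $\log g$ is convex, there is a unit number $\omega$, the direction of this node, with
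\begin{equation}\label{eqn:bad}
|c-s\omega\alpha|\,|c-s\omega\alpha'|\le1,\qquad s=\sqrt{c^2-1},
\end{equation}
for $c=\eps$. If the node is not adjacent to $p$, this also holds for $c=c_2:=(9+6\sqrt2)^{1/2}$. Put $x=c-sa$ and $x'=c-sa'$, so that $xx'\le1$. For $c=\eps$ this gives
\[
\Sigma\ge2-\sigma(a+a')+(a+a')^2\ge2-\eps/2 .
\]
The bound $\Sigma\ge 2-\eps/2$ is trivial if $\xi$ or $\xi'$ lies in $\partial L_j$, so it holds for every $j$.

Let $\theta,\theta'$ be the arguments of $\omega\alpha,\omega\alpha'$. We have $|c-s\omega\alpha|^2=x^2+4csa\sin^2(\theta/2)$. Expanding \eqref{eqn:bad}, dropping the quartic term, and applying Cauchy--Schwarz gives
\begin{equation}\label{eqn:E}
4aa'\Big(\sin\frac{|\theta|}2+\sin\frac{|\theta'|}2\Big)^2\le E:=\frac{1-(xx')^2}{cs}\Big(\frac a{x^2}+\frac{a'}{x'^2}\Big).
\end{equation}
For $0.79\le\Sigma\le1.21$ and $D\le0.383$, the quantity $xx'$ decreases in each of $\Sigma$ and $D$, and $E$ increases in each wherever it is nonnegative. This is clear for $\Sigma$. For $D$, note that $xx'=c^2-cs(a+a')+\frac{s^2}2((a+a')^2-\Sigma)$ with $a+a'>c/s$, and that $a/x^2$ is a convex function of $a^2$ for $sa/c\ge1/4$. For $c=\eps$ and $D=0.383$, direct evaluation gives $xx'>1.003$ at $\Sigma=0.81$, and
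\[
\begin{array}{c|cccc}
\Sigma&0.9&1&1.1&1.19\\\hline
E\le&0.115&0.270&0.463&0.688
\end{array}
\]

\emph{Step 2: a pair of orthogonal lines.}
Put
\[
m=\tfrac12(v\bar u+v'\bar u'),\qquad n=\tfrac12(v\bar u-v'\bar u'),\qquad\kappa=u\bar u'+v\bar v' .
\]
For $L_j$ we have $\Sigma=1+2\re(\zeta^jm)$ and $D=2|\re(\zeta^jn)|$. By Step 1, $2|m|\cos(\pi/8)\le\eps/2-1$, so $2|m|\le0.225$. The half-sum and half-difference of the unit vectors $(2v\bar u,|u|^2-|v|^2)$ and $(2v'\bar u',|u'|^2-|v'|^2)$ in $\C\times\R$ are orthogonal, with lengths $|\kappa|$ and $(1-|\kappa|^2)^{1/2}$. Hence
\begin{equation}\label{eqn:bloch}
2|n|\le\sqrt{1-|\kappa|^2},\qquad |uv'+vu'|^2=4|m|^2+(|u|^2-|u'|^2)^2\le4|m|^2/|\kappa|^2 .
\end{equation}

Choose $j$ so that $\zeta^jn$ is within angle $\pi/8$ of the imaginary axis and $\Sigma\le1$. By symmetry we may assume $j=0$. We mark quantities belonging to $L_4$ by $\perp$, and write $\beta=\alpha^\perp=(u-v)/\sqrt2$. Both lines have the same value $D\le0.383\sqrt{1-|\kappa|^2}$, and $\Sigma+\Sigma^\perp=2$. So neither has $\xi$ or $\xi'$ in its boundary, and they contain nodes $q,q^\perp\in S$ other than $p$. By Step 1, $\Sigma\ge0.81$. Since $2aa'=\sqrt{\Sigma^2-D^2}$, we get $|\alpha\alpha'|+|\beta\beta'|\ge0.92$. Since $\kappa=\alpha\bar\alpha'+\beta\bar\beta'$, \eqref{eqn:E} gives
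\begin{equation}\label{eqn:kappa}
\re\kappa\ge0.92-\tfrac12(E+E^\perp).
\end{equation}
Let $\Theta=|\theta|+|\theta'|$. Using the table separately for $\Sigma\in[0.81,0.9]$ and for $\Sigma\in[0.9,1]$, we obtain
\[
\Theta\le49^\circ,\qquad\Theta^\perp\le71^\circ,\qquad\Theta+\Theta^\perp\le110^\circ,\qquad\re\kappa\ge0.515 .
\]

Both nodes are adjacent to $p$. To see this, take $c=c_2$. Then $xx'>1.5$ at $(\Sigma,D)=(1,0.383)$, so $q$ is adjacent. Also $E<0.03$ at $(1.19,0.383)$. If $q^\perp$ were not adjacent, \eqref{eqn:kappa} would give $\re\kappa\ge0.77$, and so $D\le0.25$. This is impossible, since $xx'>1.02$ at $(1.19,0.25)$. By symmetry, we may therefore assume that
\[
q=(\eps,k,k),\qquad q^\perp=(\eps,k\mu,-k\mu),\qquad\mu\in\ip\zeta .
\]
Thus $|\arg(\alpha\alpha')|\le\Theta$ and $|\arg(\mu^2\beta\beta')|\le\Theta^\perp$.

\smallskip
\emph{Step 3: a lower bound.}
By \eqref{eqn:bloch}, $|\alpha\alpha'-\beta\beta'|=|uv'+vu'|\le0.437$. So the angle between $\alpha\alpha'$ and $\beta\beta'$ is at most $2\arcsin(0.437/0.92)<57^\circ$, and
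\[
W:=\alpha\alpha'+\beta\beta'=uu'+vv'
\]
satisfies $|W|\ge0.8$. It follows that $|\arg\mu^2|\le167^\circ$, so $\mu^2\ne-1$. Exchanging $x_1$ and $x_2$ changes the sign of $\mu$, so we may assume $\mu\in\{1,\zeta^{\pm1}\}$.

If $\mu=1$, then $|\arg W|\le71^\circ$. Suppose $\mu=\zeta$; the case $\mu=\zeta^{-1}$ is its mirror image. Then $\arg(\mu\alpha\alpha')\in[-4^\circ,94^\circ]$ and $\arg(\mu\beta\beta')\in[-116^\circ,26^\circ]$. The direction of $W$ is within $57^\circ$ of $\alpha\alpha'$. It is also within $28.5^\circ$ of $\beta\beta'$, because $|\beta\beta'|\ge|\alpha\alpha'|$. Hence $|\arg(\mu W)|\le61^\circ$.

Now $vv'\overline W=(|vv'|^2-n^2)+m^2$. By the choice of $j$, the term in parentheses has argument at most $45^\circ$ in absolute value. Moreover, $\eps|m|^2/|W|<0.04$. Therefore
\begin{equation}\label{eqn:lower}
|1+\mu\eps vv'|\ge
\begin{cases}
\sin116^\circ-0.04>0.85&\text{if }\mu=1,\\
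\sin106^\circ-0.04>0.92&\text{if }\mu=\zeta^{\pm1}.
\end{cases}
\end{equation}

\emph{Step 4: an upper bound.}
Let $L$ be a line through a node of $S$, with unit polar vector $r$. We claim that $g(r)\le2-\sqrt2$, where $g$ is extended by the same formula. If $\xi$ or $\xi'$ lies in $\partial L$, then $g(r)=0$. Otherwise, $g(x)=g(r)\cosh d(x,f)\cosh d(x,f')$ on $L$, where $f,f'$ are the projections of $\xi,\xi'$ to $L$. Multiply this identity for two nodes of $S$ on $L$. Since they are at distance at least $\cosh^{-1}\eps$, convexity of $\log\cosh$ gives $g(r)\le2/(\eps+1)=2-\sqrt2$.

Apply this to the lines through $q$ and $q^\perp$ given by Lemma \ref{lem:arr}(ii). The numbers
\[
Z=(1-kv)(1-kv'),\qquad Z^\perp=(1+k\mu v)(1+k\mu v')
\]
have modulus at most $2\sqrt2-2$. But $\mu Z+Z^\perp=(1+\mu)(1+\mu\eps vv')$. So $|1+\mu\eps vv'|<0.83$ if $\mu=1$, and $|1+\mu\eps vv'|<0.90$ if $\mu=\zeta^{\pm1}$. This contradicts \eqref{eqn:lower}.
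\end{proof}

\subsection{A tower of subgroups}

We use two kinds of height function.
\begin{enumerate}[label=(\alph*)]
\item Let $H$ be as in Proposition \ref{prop:key}, possibly trivial. Let $C\subset\B$ be a nonempty $H$-invariant closed convex set with $C/H$ compact. Let $\mathcal E$ be the intersection of a fixed $\Ga$-orbit with $N_{1+{\rm diam}X}(C)$, and put
\[
\rho=-\tfrac15\log\sum_{e\in\mathcal E}\cosh^{-5}d(\cdot,e).
\]
\item Let $H=1$ and $\rho=\log\cosh d(\cdot,o)$, for a generic point $o$.
\end{enumerate}
In case (a), $|\rho-d(\cdot,C)|$ is bounded independently of $C$. Seen from a point $x$ far from $C$, all of $\mathcal E$ lies in nearly one direction. So on a ball of fixed radius about $x$, the function $\rho$ is $C^2$-close to a Busemann function, with an error that tends to zero uniformly as $\rho(x)\to\infty$.

The \emph{level} $\ell(p)$ of a node $p$ is the third largest height of a line through $p$. Put $\Omega_p(s)=\Omega_p\cap\{\rho<s\}$.

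\begin{lemma}\label{lem:height}
There are universal constants $s_*,\eta>0$ such that the following hold in case (a), for every node $p$ with $\rho(p)\ge s_*$.
\begin{enumerate}[label=(\roman*)]\itemsep0em
\item On $\{\rho\ge s_*-1\}$, the function $\rho$ has no critical points. The only possible critical point there of its restriction to a line $L$ is a unique nondegenerate global minimum, the \emph{foot} of $L$.
\item The sets $\Omega_p(s)$ are convex in the affine coordinates at $p$. A line through $p$ of height at least $\ell(p)-\eta$ has its foot in $\Omega_p$, at distance at least $\eta$ from the boundary. Every other line through $p$ meets $\Omega_p(\ell(p)-\eta)$, and this set is nonempty.
\item If $L\ni p$ has height at least $\ell(p)-\eta$, then every other node $q\in L$ has $\ell(q)>\rho(L)+\eta$.
\item $\rho(p)-1/2<\ell(p)<\rho(p)-1/20$.
\end{enumerate}
In case (b), statements (i)--(iii) hold at all positive heights, with $\eta=0$.
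\end{lemma}

\begin{proof}
First let $\rho=\log|\ip{\cdot,\xi}|$. In affine coordinates at $p$, up to a constant factor,
\[
e^\rho=|1-z\cdot\bar\xi|/\sqrt{1-|z|^2}.
\]
The sublevel sets are ellipsoids. If the component of $\xi$ along $L_j$ has length $a$, then the foot of $L_j$ is at $|z|=a$, and $e^\rho=\sqrt{1-a^2}$ there. At least four of the lines have $a^2\le1/2$, and if $|\xi|=1$, at most two have $a<\sin(\pi/8)$. The bidisc meets $L_j$ in a disc of radius greater than $0.735$. If $a\ge0.72$, then $L_j$ has a point with $|z|=0.72$ and $e^\rho\le\sqrt{1-0.72^2}<1/\sqrt2$. Together with Lemma \ref{lem:three}, this settles case (b). It also gives (ii) and (iv) for Busemann functions with room to spare, and hence in case (a).

In case (a), all high critical points of $\rho|_L$ are nondegenerate minima, and $\rho|_L$ is proper modulo the stabilizer of $L$. This gives (i). If (iii) failed for $s_*\to\infty$ and $\eta\to0$, the two nodes would stay within bounded distance of the foot of $L$. Translating by $\Ga$ and passing to a limit would contradict Lemma \ref{lem:three}.
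\end{proof}

After a small $H$-invariant perturbation in case (a), we assume that no foot is a node, and that distinct $H$-orbits of feet and nodes have distinct heights. The three highest lines through $p$ are its \emph{top lines}. A line with a foot which is a top line of no node is \emph{free}. By (iii), a line is a top line of at most one node, and lines through $p$ with height in $[\ell(p)-\eta,\ell(p))$ are free.

Fix a regular value $s_0$. In case (a) we take $s_0\ge s_*+1$. In case (b) we take $s_0>0$ so small that $\{\rho\le s_0\}$ meets no line. For $s\ge s_0$, the set $\{\rho<s\}$ is contractible. Let $\Pi_s$ be the orbifold fundamental group of $\Psi^{-1}\{\rho<s\}/H^+$. These groups are finitely generated, and their direct limit is $H^+$. Put
\[
\Phi=\ip{a,b,c\mid a^2,b^2,c^2}.
\]
This is the group of a disc with three cone points, and its boundary subgroup $\ip{abc}$ is malnormal.

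\begin{lemma}\label{lem:tower}
The group $H^+$ is an increasing union of finitely generated subgroups $A_s$, $s\ge s_0$, where $A_s$ contains the image of $\Pi_s$. The group $A_s$ changes only in the following two ways.
\begin{enumerate}[label=(\roman*)]\itemsep0em
\item When $s$ passes the height of a free line, $A_s$ is replaced by $A_s*\Z/2$.
\item When $s$ passes the level of a node $p$, $A_s$ is replaced by $A_s*_{w_p=abc}\Phi$. Here $a,b,c$ are meridians of the top lines of $p$, represented by loops in $\Omega_p$. The element $w_p$ has infinite order, and is a product of five meridians represented by loops in $\Omega_p(\ell(p))$.
\end{enumerate}
In case (b), $H^+=R$ and $A_{s_0}=1$.
\end{lemma}

\begin{proof}
We apply stratified Morse theory \cite{GM} and van Kampen's theorem to \eqref{eqn:blowup}. When $s$ passes the height of a line $L$, the group $\Pi_s$ acquires a free factor generated by a meridian $t_L$. When $s$ passes $\rho(p)$ for a node $p$, it acquires the local relation $t_1\cdots t_8=1$.

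We now choose the generators. For $s\le\rho(p)$, project $\Omega_p(s)$ from $p$ to $\P^1$. The fibers are convex, so this is a homotopy equivalence onto an open disc, and it remains a homotopy equivalence after the lines and their images are removed. As $s$ grows, these discs increase and absorb the eight marked points. Five are absorbed before $\ell(p)$, and the other three at the heights of the top lines. We may therefore choose the generators of the top lines to be loops in $\Omega_p$, the \emph{top loops} of $p$, in such a way that the relation at $p$ reads $abc=w_p$. We base them at a generic point $x_p\in\Omega_p(\ell(p)-\eta)$. The choices for different nodes do not conflict, since different nodes have different top lines.

Say that a top line of $p$ is \emph{born} at time $\ell(p)$, and that any other line is born at its height. Define $A_s$ by a presentation: adjoin to $\Pi_{s_0}$ the involutions $t_L$ with $\rho(L)>s_0$ which are born before $s$, and impose the relations of the nodes with $\rho(p)>s_0$ and $\ell(p)<s$. Lines and nodes are taken modulo $H$. No line is born later than its height, so $w_p$ involves only generators born before $\ell(p)$. It has infinite order, because $abc$ has infinite order in the group of the exceptional curve. Hence the $A_s$ change as described. In particular, they inject into their direct limit $H^+$.
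\end{proof}

By Bass--Serre theory, each $A_s$ is almost malnormal in $H^+$. We record a consequence of case (b) for use in \S\ref{sec:proof}.

\begin{lemma}\label{lem:R}
If $K<K'<R$ are finitely generated, then $K$ is undistorted in $K'$. Moreover, $R$ has a locally free normal subgroup $R^0$ with metabelian quotient.
\end{lemma}

\begin{proof}
Use the tower of case (b). The first assertion follows from Theorem \ref{thm:lqc}, applied to a group $A_s$ containing $K'$.

For the second, we inductively define a homomorphism $R\to{\rm Isom}(\R)$ sending all meridians to reflections. In a step of type (ii), the image of $w_p$ is a reflection. Send $a,b$ to distinct reflections and solve for $c$. Let $R^0$ be the kernel. Then $R^0\cap\Phi$ is the group of a noncompact surface, so it is the free product of its boundary subgroups and a free group. By Bass--Serre theory and induction, each $R^0\cap A_s$ is free.
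\end{proof}

\subsection{Convex cocompactness}

We now work in case (a), and put $A=A_{s_0}$. These groups exhaust $H^+$ as $s_0\to\infty$, so Proposition \ref{prop:key} will follow once we show that $A$ is undistorted.

\begin{lemma}\label{lem:far}
For every $r$, there is $T_0$ with the following property. Let $d(o,C)\ge T_0$, and let $Y$ be a component of $\Psi^{-1}(N_r(o))$. Then the stabilizer of $Y$ in $R$ lies in a finitely generated group $K<R$ such that $K\cap xAx^{-1}$ is finite for all $x\in H^+$.
\end{lemma}

\begin{proof}
Moving $o$ slightly and increasing $r$, we may assume that $o$ is generic. Let $K$ be the stage at height $r$ of the tower of type (b) centered at $o$, conjugated so that it contains the stabilizer of $Y$.

By \eqref{eqn:blowup}, $V=H_1(R;\F_2)$ is spanned by the lines, with one relation for each node: the sum of its eight lines is zero. Let $\cA$ be the set of lines born before $s_0$ in the tower of $A$. Let $\cA'$ be the corresponding set for $K$. These lines pass within bounded distance of $C$ and of $o$, respectively. Here and below, bounds may depend on $s_0$ and $r$, but not on $o$.

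Killing the meridians of the lines of $\cA$ turns $A$ into $H$. Hence, for each $x\in H^+$, the image of $R\cap xAx^{-1}$ in $V$ lies in the span $\ip\cA$. The image of $K$ is $\ip{\cA'}$. A line whose class lies in $\ip\cA$ belongs to $\cA$. Indeed, take a nonempty finite sum of relations of nodes whose lines are not all in $\cA$. By Lemma \ref{lem:height}(iii), the three top lines of a node of greatest level do not cancel, and they are not in $\cA$. The same holds for $\cA'$.

\smallskip
\emph{Claim 1. If $T_0$ is large, then $\ip\cA\cap\ip{\cA'}$ is zero or is spanned by the class of one line.}

An element of the intersection is given by a sum of lines of $\cA$ and by a sum of lines of $\cA'$. These differ by the sum of the relations over a finite set $S$ of nodes. Every line outside $\cA\cup\cA'$ contains an even number of nodes of $S$.

Let $I$ be the shortest segment from $o$ to $C$. Let $C'$ be the convex hull of $o$ and a large finite subset of $C$, so that all lines in the two sums pass within bounded distance of $C'$. Consider the height function of type (a) for $C'$. If a node of $S$ of greatest level were high, then by Lemma \ref{lem:height}(iii) its top lines would contain no other node of $S$. They would also not occur in the two sums, which is impossible. So $S$ lies in a bounded neighborhood of $C'$, and hence of $C\cup I$.

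In fact, $S$ lies in a bounded neighborhood of $C\cup\{o\}$. Otherwise, take a sequence of such sets $S$ containing nodes farther and farther from both $C$ and $o$. Translate these nodes into a compact set and pass to a limit. The limit contradicts Lemma \ref{lem:tube}.

Now split $S$ into the part near $C$ and the part near $o$, and add the relations of each part to the corresponding sum. The two sums become identical, so they consist of lines passing near both $C$ and $o$. Distinct lines have disjoint boundaries, as $\Ga$ has no parabolic elements. By cocompactness, at most one line passes near both $C$ and $o$ when $T_0$ is large.

\smallskip
\emph{Claim 2. The map $\bigoplus_{x\in K\backslash H^+/A}H_1(K\cap xAx^{-1};\F_2)\to V$ is injective.}

Both kinds of step in Lemma \ref{lem:tower} are injective on $H_1(\cdot;\F_2)$, so $H_1(K;\F_2)$ injects into $V$. Let $M=\F_2[H^+/K]$. By Shapiro's lemma, it remains to show that $H_1(A;M)\to H_1(H^+;M)$ is injective. By the Mayer--Vietoris sequence, it suffices to show that $H_1(\ip{abc};M)\to H_1(\Phi;M)$ is injective at each step of type (ii).

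This can be checked on each $\Phi$-orbit in $H^+/K$. For an infinite orbit, it says that the boundary circles of a connected noncompact surface are homologically independent. A finite orbit is a single point, because $\Phi<R$ and every conjugate of $K$ is almost malnormal in $R$. In that case it says that $a+b+c\ne0$ in $H_1(\Phi;\F_2)$.

\smallskip
If the intersection in Claim 1 is spanned by a line, then this line lies in $\cA\cap\cA'$, and one of its meridians lies in some $K\cap xAx^{-1}$. By the two claims, for each group $P=K\cap xAx^{-1}$, the space $H_1(P;\F_2)$ is therefore zero or spanned by an involution of $P$. So every finite $2$-group quotient of $P$ has order at most $2$. By Lemma \ref{lem:arr}, $|P|\le2$.
\end{proof}

Let $G$ be a finitely generated group and $\cK$ a finite family of finitely generated subgroups. We write $|\cdot|_{G,\cK}$ for the word length with respect to a finite generating set together with all elements of the members of $\cK$.

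\begin{lemma}\label{lem:cone}
Let $G'=G*_{w=abc}\Phi$ or $G'=G*\Z/2$, and let $\cK'$ be such a family in $G'$. There is such a family $\cK$ in $G$, each member of which is conjugate into a member of $\cK'$, with $|g|_{G,\cK}\le{\rm const}\cdot|g|_{G',\cK'}$ for all $g\in G$.
\end{lemma}

\begin{proof}
We treat the amalgam; the free product is similar and simpler. Let $v$ be the vertex of the Bass--Serre tree fixed by $G$. Each $K\in\cK'$ acts cocompactly on the subtree spanned by $Kv$. The edge stabilizers are cyclic, so the vertex stabilizers are finitely generated. Choose representatives for the finitely many $K$-orbits of edges. Then every element of $K$ has a reduced expression whose syllables lie in finitely many sets $fJf'$. Here $J$ is a subgroup of $G$ or $\Phi$ conjugate to a vertex stabilizer of $K$, and $f,f'$ lie in the same factor. Put the groups $J<G$ into $\cK$. If some $J<\Phi$ contains a conjugate of $w^j$ with $j\neq0$, also put $\ip{w^j}$ into $\cK$.

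Write $g\in G$ as a product of $n$ generators of $G'$ and elements of members of $\cK'$. This gives a closed path in the tree made of $n$ geodesics. It has at most $n$ syllables at $v$, at most $n$ excursions from $v$, and at most $2n$ syllables at neighbors of $v$. Each excursion represents a power of $w$. If $\ip{w^j}$ was put into $\cK$, we are done.

Otherwise, in the Cayley tree of $\Phi$, the left cosets of the groups $J<\Phi$ have uniformly bounded projections to the axis of $w$. So do the left cosets of $\ip w$ other than $\ip w$ itself, which account for the deeper parts of an excursion. Hence the absolute values of the exponents of all the excursions add up to $O(n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
We say that a subset of the domain of $\Psi$ \emph{lies over} a set $U$ if its image is contained in $U$. Fix a generic base point $z_0$ over $\{\rho<s_0\}$, and let $Y_s$ be the component of $\Psi^{-1}\{\rho<s\}$ containing it. A point of $xY_s$, $x\in H^+$, has a well defined \emph{label} $xA_s$. An \emph{$s$-path} is a concatenation of paths over $\{\rho<s\}$ and lifts of top loops of nodes of level less than $s$. The label is constant along an $s$-path.

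Let $g\in A$. Divide the geodesic from $z_0$ to $gz_0$ into $n\le d(z_0,gz_0)+1$ \emph{pieces} of length at most $1$, and perturb it off the preimage of the lines. For large $s$, every piece is an $s$-path. We will lower $s$, in steps of a small universal size $\eta'\le\eta$, to a value $T$ independent of $g$. The endpoints will stay fixed, and the number of pieces will not increase.

\smallskip
\emph{One step.} Let $s'=s-\eta'\ge T$. For a free line with height in $[s',s)$, a \emph{lasso} is a small meridian loop near its foot, based in $\{\rho<s'\}$. By Lemma \ref{lem:tower}, $A_s$ is obtained from $A_{s'}$ in two stages. First, the lassos are added as free factors, giving a group $A'$. Then a copy of $\Phi$ is attached along $w_p\in A'$ for each orbit of nodes with $\ell(p)\in[s',s)$. By Lemma \ref{lem:height}(ii) and (iii), $w_p$ is a product of lassos and loops in $\Omega_p(s')$.

We first rewrite the portions of the path over $\{\rho<s\}$. Fix a small universal $\tau>0$. Outside the $\tau$-balls about feet and nodes, there is a vector field of norm at most $1$, tangent to the lines, along which $\rho$ decreases at a definite rate depending only on $\tau$. If $\eta'$ is small enough, flowing for a short time pushes these portions into the union of $\{\rho<s'\}$ and the $2\tau$-balls. Subdivide, and join the subdivision points to $\{\rho<s'\}$ by short descending arcs. What remains above $s'$ is a collection of paths in $3\tau$-balls, with endpoints in $\{\rho<s'\}$.

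If such a ball is close to a node $p$, or is centered at the foot of a top line of $p$ of height less than $s$, then it lies in $\Omega_p$ and $\ell(p)<s$. The group of $\Omega_p(s)$ is generated by top loops, lassos, and loops in $\Omega_p(s')$. Any other ball meets a single line. A path in it can either be pushed into $\{\rho<s'\}$, or differs from such a path by a lasso. So, after changes of bounded diameter, every piece consists of paths over $\{\rho<s'\}$, lifts of lassos, and lifts of top loops.

Next, follow the path in the Bass--Serre tree of $A_s$ over $A'$. It begins and ends at the vertex $A'$. Each excursion from this vertex leaves and returns through the same edge. So its endpoints are joined by a lift of a power of $w_p$, where $p$ is the node at whose top loop the excursion begins. Replace the excursion by this lift, and count the lift as part of the piece in which the excursion began. Some other pieces may be shortened or deleted. Then do the same in the tree of the free product $A'$. There the excursions are closed paths, and we delete them. Now every piece is an $s'$-path.

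\smallskip
\emph{The pieces stay small.} There is a universal constant $c$ with the following property. The image under $\Psi$ of each point created in the step from $s$ to $s'$ has height within $c$ of $s$, and lies within distance $c$ of the image of an earlier point of the same piece. Trace a point of a final piece back to the original geodesic. We get a chain of jumps of length at most $c$, with at most one jump for each step. The nearest point projection to the convex set $\overline{N_T(C)}$ shrinks the jump made at step $s$ to length $O(e^{-(s-T)})$. These lengths have a universally bounded sum, and all points of the final path have height at most $T+c$.

Hence there is a constant $r$, independent of $T$ and $g$, such that each final piece is of one of two kinds. Either it is part of an original piece, or it lies over a ball of radius $r$ whose center is at distance at least $T-r$ from $C$. Choose $T$ so large that Lemma \ref{lem:far} applies to balls of radius $r+1$ centered at distance at least $T-r-1$ from $C$.

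\smallskip
\emph{Conclusion.} The endpoints of the final pieces have label $A_T$. We can therefore write them as $g_iy_i$, with $g_i\in A_T$ and $y_i$ in a fixed compact set, where the first $g_i$ is $1$ and the last is $g$. For a piece of the first kind, $g_{i-1}^{-1}g_i$ lies in a fixed finite set. A piece of the second kind, translated by $g_{i-1}^{-1}$, lies in one of finitely many components $Y$ as in Lemma \ref{lem:far}. By \eqref{eqn:blowup}, such a component lies within bounded distance of an orbit of its stabilizer in $R$. So $g_{i-1}^{-1}g_i$ lies in the product of the corresponding group $K$ and a fixed finite set.

Let $\cK$ be this finite family of groups. Choose $T'$ so that $A_{T'}$ contains them and the finite sets. Then $|g|_{A_{T'},\cK}=O(n)$. Apply Lemma \ref{lem:cone} to the finitely many steps between $A$ and $A_{T'}$. By Lemma \ref{lem:far}, the resulting family in $A$ consists of finite groups. So the word length of $g$ in $A$ is $O(d(z_0,gz_0)+1)$, and $A$ is convex cocompact.
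\end{proof}

\section{Proof of the main results}\label{sec:proof}

Fix a torsion-free subgroup $\Ga_0<\Ga$ of finite index, and let $\varphi_0$ be the restriction of $\varphi$ to $\Ga_0\cap\varphi^{-1}(\Ga_0)$. The groups $N_n=\ker\varphi_0^n$ form an increasing sequence with $N_0=1$, and $N_n$ has finite index in $R_n$. By Proposition \ref{prop:key} and induction,
\begin{equation}\label{eqn:exh}
\varphi_0^{-n}(H)\text{ is exhaustible for every convex cocompact $H<\Ga_0$ of infinite index.}
\end{equation}
In particular, $N_n$ is exhaustible. By Lemmas \ref{lem:spec} and \ref{lem:kernel}, the groups $N_n$ contain convex cocompact subgroups with critical exponents arbitrarily close to $4$. We now fill in the smaller values.

\begin{lemma}\label{lem:dense}
Let $A<N_m$ be convex cocompact. Then the numbers $\lambda_0(K)$, for $K<A$ convex cocompact, are dense in $[\lambda_0(A),4]$.
\end{lemma}

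\begin{proof}
It suffices to prove density in $[\lambda_0(A\cap N_{n+1}),\lambda_0(A\cap N_n)]$ for each $n<m$. Let $\bar A=\varphi^n(A\cap N_{n+1})$, a subgroup of $R\cap\Ga_0$. For $H<\bar A$, put $H^*=A\cap\varphi_0^{-n}(H)$. Thus $\varphi^n$ maps $H^*$ onto $H$, with kernel $A\cap N_n$. By Lemmas \ref{lem:spec} and \ref{lem:R}, there is a finitely generated free group $F<\bar A\cap R^0$ with $\lambda_0(F^*)$ as close as we like to $\lambda_0(A\cap N_{n+1})$.

The group $R$ is exhaustible, so by Lemma \ref{lem:R} every finitely generated $H<F$ is convex cocompact. By \eqref{eqn:exh}, $H^*$ is exhaustible. Hence $\lambda_0(H^*)$ is a limit of numbers $\lambda_0(K)$ with $K<A$ convex cocompact. It remains to show that the numbers $\lambda_0(H^*)$ are dense in $[\lambda_0(F^*),\lambda_0(A\cap N_n)]$.

Since $F$ is convex cocompact, there is an $F$-equivariant Lipschitz map from $\B$ to a Cayley tree $\mathcal T$ of $F$. Composing it with $\Psi^n$ gives uniformly Lipschitz maps $\B/H^*\to\mathcal T/H$. Take a subgroup $H_0<F$ of finite index such that $\mathcal T/H_0$ has girth at least $10D$. Delete the edges outside a spanning tree one at a time. This gives a chain $H_0>H_1>\dots>H_l=1$.

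Let $e\in\mathcal T/H_i$ be the midpoint of the next edge to be deleted. Both the complement of $e$ and the ball of radius $3D$ about $e$ lift to $\mathcal T/H_{i+1}$. So their preimages in $\B/H_i^*$ lift to $\B/H_{i+1}^*$. Choose functions $\chi_1,\chi_2$ supported in these preimages, with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_j|=O(1/D)$. For $f\in C_c^\infty(\B/H_i^*)$,
\[
\int|\nabla f|^2=\sum_j\int|\nabla(\chi_jf)|^2-\sum_j\int|\nabla\chi_j|^2f^2\ge\big(\lambda_0(H_{i+1}^*)-O(D^{-2})\big)\int f^2 .
\]
So the numbers $\lambda_0(H_i^*)$ increase from $\lambda_0(F^*)$ to $\lambda_0(A\cap N_n)$ in steps of size $O(D^{-2})$. Let $D\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Lemma \ref{lem:dense}, the discussion before it, and Theorem \ref{thm:EPSC} give density in $[2,4)$. By \cite{CLWY}, the exponents of the free convex cocompact subgroups of $\Ga$ are dense in $[0,\delta_\Ga/2]=[0,2]$.
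\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The values $t\in[0,2]$ are attained by convex cocompact Fuchsian groups acting on a complex geodesic, and $t=4$ is attained by $\Ga_0$. Let $2<t<4$. Choose a convex cocompact group $A<N_m$ with $\delta_A>t$.

Pick two points of the domain of discontinuity of $A$ which lie in different orbits. Let $\gamma_u$ be the transvection of length $u$ along the geodesic joining them, and let $o$ be a point of this geodesic. By the usual ping-pong argument, there are $u_0$ and $c$ such that, for $u\ge u_0$, the group $\ip{A,\gamma_u}$ is a convex cocompact free product $A*\Z$, and
\begin{equation}\label{eqn:pingpong}
d(o,a_0\gamma_u^{n_1}a_1\cdots\gamma_u^{n_l}a_lo)\ge\sum_i d(o,a_io)+u\sum_i|n_i|-cl
\end{equation}
for every reduced word.

For $K<A$, let $\widehat K$ be the preimage of $K$ under the retraction $\ip{A,\gamma_{u_0}}\to A$. We claim that there is $\nu>0$, independent of $K$, such that
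\begin{equation}\label{eqn:gain}
\delta_{\widehat K}\ge\min(4,\delta_K+\nu).
\end{equation}
Write $x\in K$ as a geodesic word in a fixed finite generating set of $A$. Its length $l$ is at least $c_1d(o,xo)$. For $I\subset\{1,\dots,l\}$, insert $\gamma_{u_0}$ after the letters indexed by $I$. The resulting elements $x_I\in\widehat K$ are all distinct. Geodesic words in $A$ give uniform quasigeodesics in $\B$, so $d(o,x_Io)\le d(o,xo)+c_2|I|$. Here $c_1,c_2>0$ depend only on $A$ and $\gamma_{u_0}$. For $0\le s\le4$, we obtain
\[
\sum_{y\in\widehat K}e^{-sd(o,yo)}\ge\sum_{x\in K}e^{-sd(o,xo)}(1+e^{-4c_2})^{c_1d(o,xo)} .
\]
This proves \eqref{eqn:gain} with $\nu=c_1\log(1+e^{-4c_2})$.

By Lemma \ref{lem:dense}, there is a convex cocompact $K<A$ with $\max(2,t-\nu)<\delta_K<t$. Then $\delta_{\widehat K}>t$. For a finite set $B\ni1$ of representatives of distinct cosets in $K\backslash A$, put
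\[
G_u=\ip{K,\ b\gamma_ub^{-1}:b\in B}.
\]
The $A$-syllables of the elements of $G_u$ lie in $B^{-1}KB$. It follows that $G_u$ is undistorted in $A*\Z$. So the groups $G_u$, $u\ge u_0$, form a continuous family of convex cocompact representations of one torsion-free group.

As $B$ grows, the groups $G_{u_0}$ exhaust $\widehat K$. By Lemma \ref{lem:spec}, we can fix $B$ with $\delta_{G_{u_0}}>t$. On the other hand, the Poincar\'e series of $K$ converges at $t$. By \eqref{eqn:pingpong}, the Poincar\'e series of $G_u$ at $t$ is at most
\[
\sum_{l\ge0}c_3^{\,l+1}\Big(\sum_{n\ne0}e^{-tu|n|}\Big)^l ,
\]
with $c_3$ independent of $u$. This is finite for large $u$, and then $\delta_{G_u}\le t$. By Theorem \ref{thm:cont}, $\delta_{G_u}=t$ for some $u$.
\end{proof}

\begin{remark}
The argument depends on the virtual endomorphism $\varphi$ and on the geometry of its branch locus, and we know of no analog in higher dimensions. We do not determine whether the critical exponents of convex cocompact subgroups of $\PU(m,1)$ accumulate at $2m$ for $m\ge3$, or whether those of arbitrary discrete subgroups do so for $m\ge4$.
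\end{remark}

\end{document}
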